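\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Locally reflexive $C^*$-algebras are $1$-subexponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pisier \cite{P1,P2} used random matrices to construct a non-exact $C^*$-algebra whose finite dimensional subspaces $E$ have subexponential growth $K_E(N,1+\vp)$. We show that slow growth is forced by a classical property. In any locally reflexive $C^*$-algebra, every $n$-dimensional subspace $E$ satisfies
$$K_E(N,1+\vp)\le N^{9\vp^{-1}\log(2n+1)}\qquad(0<\vp\le1)$$
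for all large $N$. Local reflexivity is now known not to imply exactness \cite{ZD}, but this estimate extends three theorems from exact to locally reflexive algebras: the operator space Grothendieck theorem for their subspaces, the strong convergence of Gaussian matrices with coefficients in the algebra, and Haagerup's theorem that quasitraces are traces.\\
The estimate is sharp: an exponent of order $\log n$ occurs in locally reflexive reduced group $C^*$-algebras.
\end{abstract}

\noindent Let $E$ be a finite dimensional operator space and let $C>1$. For a linear map $u$ on $E$ we write $u_N=Id_{M_N}\otimes u$. As in \cite{P2}, $K_E(N,C)$ is the least $K$ for which some linear map $u:E\to M_K$ satisfies
\begin{equation}\label{growth}
\forall x\in M_N(E)\qquad C^{-1}\|x\|\le\|u_N(x)\|\le\|x\|.
\end{equation}
A $C^*$-algebra $A$ is exact iff $K_E(N,1+\vp)$ is bounded in $N$ for every $\vp>0$ and every finite dimensional $E\subset A$. It is called $1$-subexponential if, for the same $\vp$ and $E$, we have $\log K_E(N,1+\vp)=o(N)$.

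The algebra $A$ is locally reflexive if every complete contraction from a finite dimensional operator space into $A^{**}$ is a point-weak$^*$ limit of complete contractions into $A$. We will use the following equivalent form (\cite{EH}, see also \cite[Ch.~9]{BO}): for every $C^*$-algebra $B$, the canonical $*$-homomorphism
\begin{equation}\label{LR}
B\otimes A^{**}\to(B\otimes_{\min}A)^{**}
\end{equation}
is continuous for the minimal norm. Local reflexivity passes to $C^*$-subalgebras and to unitizations.

\begin{rem}\label{history}
Kirchberg \cite{K1} proved that exact $C^*$-algebras are locally reflexive, and he asked in \cite{K2} about the converse. It holds for uniform Roe algebras \cite{Sa} and for the reduced $C^*$-algebras of certain wreath products \cite{DD}. Zhao and Dong \cite{ZD} have recently shown that it fails in general, their counterexample being a reduced group $C^*$-algebra.

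The algebra of \cite{P1,P2}, generated by block diagonal sums of Gaussian matrices, is a non-exact algebra of a different kind. Its growth is polynomial, but it is not locally reflexive. Indeed, it is an extension of an exact algebra by a nuclear ideal, and local reflexivity would make the extension locally split, and the algebra exact \cite{EH}. Thus Theorem \ref{main} below places the locally reflexive algebras strictly between the exact ones and those of polynomial growth.
\end{rem}

\noindent{\bf Notation.} $\Tr$ is the unnormalized trace on $M_N$. If $A,B$ are unital and $\omega$ is a state on $B\otimes_{\min}A$, its marginal is the state $a\mapsto\omega(1\otimes a)$ on $A$.

\medskip
Everything rests on the following statement, in which one state controls all the matrix levels at once.

\begin{thm}\label{dom}
Let $A$ be a separable unital locally reflexive $C^*$-algebra, let $E\subset A$ be finite dimensional and let $\vp>0$. There are a state $\phi$ on $A$ and $\delta>0$ such that, for every $N$, every self-adjoint $x\in M_N(E)$ with $\|x\|\le1$ and every $a\in A_+$,
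$$x\le1\otimes a\quad\text{and}\quad\phi(a)\le\delta\qquad\Longrightarrow\qquad x\le\vp1.$$
\end{thm}

\begin{proof}
We claim that every state $\psi$ on $A$ has a weak$^*$ open neighbourhood $U_\psi$ and a number $\delta_\psi>0$ with the following property: if $x,a$ are as in the statement, $x\le1\otimes a$ and $\psi(a)\le\delta_\psi$, then $\omega(x)\le\vp$ for every state $\omega$ on $M_N(A)$ with marginal in $U_\psi$. The theorem follows from this. Cover the state space by $U_{\psi_1},\dots,U_{\psi_m}$, and take $\phi=m^{-1}\sum\psi_i$ and $\delta=m^{-1}\min\delta_{\psi_i}$.

Suppose that the claim fails at $\psi$. The state space is metrizable, so there are self-adjoint contractions $x_j\in M_{N_j}(E)$, elements $a_j\in A_+$ and states $\omega_j$ on $M_{N_j}(A)$, whose marginals tend to $\psi$, such that
$$x_j\le1\otimes a_j,\qquad\psi(a_j)\le4^{-j},\qquad\omega_j(x_j)>\vp.$$
Let $B$ be the $\ell_\infty$-direct sum of the algebras $M_{N_j}$, and let $z_k\in B$ be the projection onto the summands with $j\ge k$. Since $\dim E<\infty$, the sequence $x=(x_j)$ is a self-adjoint contraction in $B\otimes E$. View each $\omega_j$ as a state on $B\otimes_{\min}A$, and let $\omega$ be their limit along a free ultrafilter. Then $\omega$ has marginal $\psi$, and we have $\omega(x)\ge\vp$ and $\omega(z_k\otimes1)=1$ for all $k$. By \eqref{LR}, $\omega$ extends to a state $\bar\omega$ on $B\otimes_{\min}A^{**}$ whose marginal is the normal extension of $\psi$.

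Let $b_k\in A^{**}$ be the limit, as $l\to\infty$, of the decreasing sequence $(1+\sum_{j=k}^l2^ja_j)^{-1}$. Since $1-(1+s)^{-1}\le s$ for $s\ge0$, we have
$$\psi(1-b_k)\le\sum\nolimits_{j\ge k}2^j\psi(a_j)\le2^{1-k}.$$
For $j\ge k$ we have $b_k\le(1+2^ja_j)^{-1}$, and hence
$$\|b_k^{1/2}a_jb_k^{1/2}\|=\|a_j^{1/2}b_ka_j^{1/2}\|\le2^{-j}.$$
Put $w_k=z_k\otimes b_k^{1/2}$. The algebra $B\otimes_{\min}A^{**}$ embeds in $\oplus_jM_{N_j}(A^{**})$, and looking at each coordinate we find $w_kxw_k\le2^{-k}$. On the other hand
$$\bar\omega((1-w_k)^2)\le\bar\omega(1-w_k^2)=\psi(1-b_k)\le2^{1-k}.$$
By Cauchy--Schwarz,
$$\omega(x)\le\bar\omega(w_kxw_k)+2\,\bar\omega((1-w_k)^2)^{1/2}\le2^{-k}+2\cdot2^{(1-k)/2}.$$
For large $k$ this contradicts $\omega(x)\ge\vp$.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a locally reflexive $C^*$-algebra, let $E\subset A$ have dimension $n$ and let $0<\vp\le1$. Then for all sufficiently large $N$
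$$K_E(N,1+\vp)\le N^{9\vp^{-1}\log(2n+1)}.$$
In particular $A$ is $1$-subexponential.
\end{thm}

\begin{proof}
We may assume that $A$ is separable and unital. Let $F$ be the span of $1$, $E$ and $\{a^*\mid a\in E\}$. Put $\eta=\vp/4$ and $t=1-\eta$. Let $\phi,\delta$ be given by Theorem \ref{dom} for $F$ and $\eta/3$, and let $(\pi,H,\xi)$ be the GNS representation of $\phi$. For $p\ge1$ let
$$H_p={\rm span}\{\pi(a_1\cdots a_p)\xi\mid a_1,\dots,a_p\in F\}.$$
These spaces increase with $p$, and $\dim H_p\le(2n+1)^p$. Let $u:A\to B(H_p)$ be the compression of $\pi$ to $H_p$. It is unital and completely positive.

Let $x\in M_N(E)$ have norm $1$, and set
$$y=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}\in M_{2N}(F),\qquad z=(y-t)/2.$$
Then $\|z\|\le1$, and the top of the spectrum of $z$ is $\eta/2$. By Cauchy--Schwarz, any positive $h\in M_{2N}(A)$ satisfies $h\le2N\,1\otimes(\Tr\otimes Id)(h)$. Therefore
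$$z\le z_+\le1\otimes a,\qquad\text{where }a=2N(\Tr\otimes Id)(z_+).$$
Since $\eta/2>\eta/3$, Theorem \ref{dom} gives $\phi(a)>\delta$.

By functional calculus $z_+\le(y/t)^{2p}$. Moreover $\pi_{2N}(y)^p$ and $u_{2N}(y)^p$ agree on the vectors $e_i\otimes\xi$, and $\|u_{2N}(y)\|=\|u_N(x)\|$. Hence
$$\delta<2Nt^{-2p}\sum_{i=1}^{2N}\|\pi_{2N}(y)^p(e_i\otimes\xi)\|^2\le4N^2t^{-2p}\|u_N(x)\|^{2p}.$$
Assume that $N\ge3$ and $N^2\ge4/\delta$, and take $p=\lceil2\eta^{-1}\log N\rceil\le9\vp^{-1}\log N$. Then
$$\|u_N(x)\|\ge tN^{-2/p}\ge(1-\eta)e^{-\eta}\ge1-\vp/2\ge(1+\vp)^{-1}.$$
So \eqref{growth} holds with $C=1+\vp$ and $K=\dim H_p$.
\end{proof}

Let $Y_1^{(N)},Y_2^{(N)},\dots$ be independent $N\times N$ matrices with i.i.d.\ centred complex Gaussian entries of variance $1/N$, and let $(c_j)$ be a free circular system. For exact algebras, (i) below is due to Haagerup and Thorbj\o rnsen \cite{HT2}, and (ii) to Pisier and Shlyakhtenko \cite{PS}, after \cite{JP}.

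\begin{cor}\label{cons}
Let $A$ and $B$ be locally reflexive $C^*$-algebras.
\begin{itemize}
\item[(i)] For every $k$ and every $*$-polynomial $P$ with coefficients in $M_k(A)$, we have almost surely $\|P(Y_j^{(N)})\|\to\|P(c_j)\|_{\min}$.
\item[(ii)] For any subspaces $E\subset A$ and $F\subset B$, every completely bounded map $u:E\to F^*$ factors as $u=wv$ through the direct sum of a row and a column Hilbert space, with $\|v\|_{cb}\|w\|_{cb}\le8\|u\|_{cb}$.
\item[(iii)] No subspace of $A$ is completely isomorphic to $OH$, to $R+C$, or to an infinite dimensional maximal operator space.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{main} and \cite[\S4]{P2}, all matrix algebras over $A$ and $B$ are $1$-subexponential. Chen, Garza-Vargas and van Handel \cite[Cor.~1.2]{CGV} proved that independent GUE matrices converge strongly, almost surely, with coefficients in any $1$-subexponential space. Taking real and imaginary parts gives (i).

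It is proved in \cite{P2} that $1$-subexponential spaces are completely $2$-tight, and that for completely $C_E$-tight and $C_F$-tight spaces the factorization in (ii) holds with constant $2C_EC_F$. It is also proved there that the spaces in (iii) are not subexponential with any constant.
\end{proof}

By a quasitrace on a unital $C^*$-algebra $A$ we mean a normalized $2$-quasitrace. This is a function $\tau:A_+\to[0,\infty)$ with $\tau(1)=1$ and $\tau(x^*x)=\tau(xx^*)$, which is additive on commuting elements and extends to $M_2(A)_+$ with the last two properties. By \cite{BH}, $\tau$ extends to all matrix algebras over $A$, and $d_\tau(x)=\lim_j\tau(x^{1/j})$ is additive on direct sums and monotone for Cuntz subequivalence $\precsim$. For $x\in A_+$, the restriction of $\tau$ to $C^*(1,x)$ is given by a probability measure $\mu_x$, and $d_\tau(f(x))=\mu_x\{f>0\}$ for continuous $f\ge0$.

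Haagerup \cite{H} proved that quasitraces on exact algebras are traces. The next proof combines his Fock space estimate with the use of random matrices in \cite{HT1}.

\begin{thm}\label{qt}
Every quasitrace on a unital locally reflexive $C^*$-algebra $A$ is a trace.
\end{thm}

\begin{proof}
We must show that $\tau(a+b)=\tau(a)+\tau(b)$ for $a,b\in A_+$. Adding $1$ to both and rescaling, we may assume that $a,b$ are invertible and $a+b\le1$.

Fix $k$ and put $g_i(t)=\min\{1,(kt-i)_+\}$ for $0\le i<k$, so that $\sum g_i(t)=kt$ on $[0,1]$. For $0\le x\le1$ let $\hat x=\oplus_ig_i(x)$. If $0\le s<1$, the number of $i$ with $g_i(t)>s$ differs from $kt$ by at most $1$. Integrating against $\mu_x$ gives
\begin{equation}\label{rank}
|d_\tau((\hat x-s)_+)-k\tau(x)|\le1.
\end{equation}
Let $X_0,X_1$ be the two matrices $\widehat{a+b}$ and $\hat a\oplus\hat b$, in either order. We claim that for every $m\ge1$ there is $s\in(0,1)$ such that
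\begin{equation}\label{comp}
m\,d_\tau((X_0-s)_+)\le(m+1)\,d_\tau(X_1).
\end{equation}
Combining this with \eqref{rank}, dividing by $km$ and letting $k,m\to\infty$, we obtain both inequalities between $\tau(a+b)$ and $\tau(a)+\tau(b)$.

To prove \eqref{comp}, let $(x_i)$ and $(y_j)$ be the entries of the diagonal contractions $X=X_0\otimes1_m$ and $X'=X_1\otimes1_{m+1}$. With $h=k(a+b)$ we have $\sum x_i=mh$ and $\sum y_j=(m+1)h$. Put $r=(m/(m+1))^{1/2}$ and
$$z_{ji}=y_j^{1/2}((m+1)h)^{-1/2}x_i^{1/2}.$$
Then $\sum_jz_{ji}^*z_{ji}=x_i$ and $\sum_iz_{ji}z_{ji}^*=r^2y_j$.

Realize a free circular system as $c_{ji}=v_{ji}+w_{ji}^*$, where all the $v_{ji},w_{ji}$ are isometries with mutually orthogonal ranges. The rectangular matrix $Z=[z_{ji}\otimes c_{ji}]$ splits accordingly as $Z=V+W$, with $V^*V=X\otimes1$ and $WW^*=r^2X'\otimes1$. Thus $\|W\|\le r$, and
$$Z^*Z\ge(1-r)V^*V-(r^{-1}-1)W^*W\ge(1-r)(X\otimes1-r).$$
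Let $Q\ge0$ be the difference of the two extreme terms, and fix $s\in(r,1)$. Apply Corollary \ref{cons}(i) to the polynomial $\|Q\|1-Q$. We find $N$ and matrices $Y_{ji}\in M_N$ such that $Z_N=[z_{ji}\otimes Y_{ji}]$ satisfies
$$Z_N^*Z_N\ge(1-r)(X\otimes1_N-s).$$
Compressing this inequality by the square root of $(X-s)_+\otimes1_N$ shows that $(X-s)_+\otimes1_N\precsim Z_N^*Z_N$. Since $Z_N$ has $X'^{1/2}\otimes1_N$ as a left factor, we also have $Z_N^*Z_N\sim Z_NZ_N^*\precsim X'\otimes1_N$. Applying $d_\tau$ and dividing by $N$ gives \eqref{comp}.
\end{proof}

\begin{rem}
Together with \cite{BH,BR}, this shows that a stably finite unital locally reflexive $C^*$-algebra has a tracial state, and that every state on its ordered $K_0$-group is induced by one. The proof of Theorem \ref{qt} uses only that $A$ is $1$-subexponential, so it also applies to the algebra of \cite{P1}.
\end{rem}

The rest of the paper shows that the exponent in Theorem \ref{main} has the right order in $n$ (Theorem \ref{sharp}). The examples are graphical small cancellation groups. That a non-exact group can have a locally reflexive reduced $C^*$-algebra is the theorem of \cite{ZD}, and we claim no novelty for it. Here we need groups with very many defining graphs of each size, and we give a complete proof of local reflexivity for these.

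\medskip
\noindent{\bf Notation.} Fix $C>1$ and an integer $D\ge1$. Choose a prime $p\equiv1\pmod4$ so large that $d=p+1$ satisfies
\begin{equation}\label{gap}
d/C\ge2\sqrt{d-1}+3.
\end{equation}
By \cite{LPS} there are finite connected bipartite $d$-regular graphs $\Theta_n$, of girth $g_n\to\infty$, with $\diam\Theta_n\le2g_n$. We may assume that $g_1\ge24$ and that the integers $k_n=\lceil g_n/24\rceil$ increase strictly. The number $N_n$ of vertices of $\Theta_n$ is at most $d^{2g_n+1}\le d^{49k_n}$.

Let $\cl F_n$ consist of $N_n^{2D+1}$ disjoint copies of $\Theta_n$, and let $\cl F=\cup_n\cl F_n$. In each graph we orient all edges from one side of the bipartition to the other. A path is reduced if it does not backtrack. A labelling of the edges is reduced if reduced paths carry freely reduced words.

The next lemma is a variant of Osajda's construction \cite{O}.

\begin{lem}\label{label}
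The graphs of $\cl F$ have a reduced labelling by a set $S$ with $|S|=(16d^{200D})^4$ such that, whenever two distinct reduced paths of length $\ell\ge1$ carry the same label:
\begin{itemize}
\item[(a)] $\ell<\min(g,g')/24$, where $g,g'$ are the girths of the graphs containing them;
\item[(b)] if they lie in the same graph, their origins are at distance $>48\ell$.
\end{itemize}
\end{lem}

\begin{proof}
Put $M=d^{200D}$ and $q=(16M)^2$. We colour the vertices of $\cl F_1,\cl F_2,\dots$ in turn with $q$ colours. At stage $n$, colour $\cl F_n$ uniformly at random. A $k$-path is a simple path with $k$ vertices. A bad event of order $k$ says that two $k$-paths $(v_i)$ and $(v_i')$, the first in $\cl F_n$, have the same sequence of colours, in one of two situations:
\begin{itemize}
\item they lie in the same graph, $v_i\ne v_i'$ for all $i$, and $\dist(v_1,v_1')\le48k$;
\item they lie in different graphs, the second in $\cl F_m$ with $m\le n$, and $k=k_m$.
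\end{itemize}
In the first situation the pairs $\{v_i,v_i'\}$ form a loopless multigraph of degree at most $2$, so they impose at least $k/2$ independent equalities. In the second they impose $k$. So a bad event of order $k$ has probability at most $q^{-k/2}=(16M)^{-k}$.

Such an event depends on at most $2k$ vertices. A given vertex is involved in at most
$$2kd^{2k}\big(d^{48k+1}+d^{49(2D+2)k}\big)\le M^k$$
events of order $k$. Since $\prod_{j\ge1}(1-(4M)^{-j})^{2kM^j}\ge e^{-4k/3}\ge4^{-k}$, the Lov\'asz local lemma \cite{AS} applies with the weights $(4M)^{-k}$. It gives a colouring with no bad event.

In particular (take $k=1$), distinct vertices at distance at most $2$ have distinct colours. So two distinct paths with the same colours satisfy $v_i\ne v_i'$ for all $i$. Label each oriented edge by the pair of colours of its ends. This labelling is reduced, and the label of a path determines its colours.

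If (a) failed with $\min(g,g')=g_m$, the first $k_m$ vertices of the two paths would produce a bad event, because $\diam\Theta_m\le48k_m$. By (a) the two paths are simple, and (b) follows.
\end{proof}

\noindent{\bf Notation.} Let $\cl R\subset\cl F$ be any subfamily. Let $\Gamma$ be the group generated by $S$ whose relators are the labels of the closed paths in the graphs of $\cl R$. We identify $\Gamma$ with its Cayley graph, in which $x$ is joined to $xs$, and we write $|x|=\dist(e,x)$. All relators have even length, so $|x|$ changes by exactly $1$ along each edge.

A \emph{cell} is the image of a label-preserving map from a graph of $\cl R$ into $\Gamma$. We write $g(\Delta)$ for the girth of the graph that gives the cell $\Delta$. By Lemma \ref{label}(a), $\cl R$ satisfies the graphical $C'(1/24)$ condition, and
\begin{equation}\label{piece}
\text{a reduced path in two distinct cells $\Delta,\Delta'$ has length }<\tfrac1{24}\min(g(\Delta),g(\Delta')).
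\end{equation}
We use two standard facts.
\begin{itemize}
\item[(F1)] The maps defining the cells are isometric embeddings, and cells are convex \cite[Lemma 2.15]{GS}.
\item[(F2)] Let $w$ be a vertex of a simple closed path in $\Gamma$. Then there is a subpath, not having $w$ in its interior, which is part of a simple cycle $\Lambda$ in some cell and has length $>\frac78|\Lambda|$.
\end{itemize}
Fact (F2) is Greendlinger's lemma. The path bounds a disc diagram whose faces are simple cycles in cells and whose interior arcs are pieces \cite[Lemma 2.4]{GS}. If there is more than one face, the curvature formula \cite[Lemma 2.14]{GS} gives two faces with one exterior arc and at most three interior arcs. One of these two exterior arcs does not have $w$ in its interior.

\begin{lem}\label{exit}
Let $\Delta$ be a cell or a single vertex, with $e\notin\Delta$. Let $\alpha,\beta$ be geodesics from $u,u'\in\Delta$ to $e$ which meet $\Delta$ only at their origins. Assume that $u\ne u'$ if $\Delta$ is a cell, and that the first edges of $\alpha,\beta$ differ if $\Delta$ is a vertex. Then some cell $\Delta'$ contains initial segments of both $\alpha$ and $\beta$ of length at least $g(\Delta')/3$.
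\end{lem}

\begin{proof}
Let $w$ be the first vertex of $\alpha$ after $u$ that lies on $\beta$. Let $\sigma$ be a geodesic from $u'$ to $u$, which lies in $\Delta$ by (F1). Then $\alpha[u,w]$, $\beta[u',w]$ and $\sigma$ form a simple closed path. Take a subpath $\chi$ and a cycle $\Lambda$ in a cell $\Delta'$ as in (F2).

A geodesic subpath of $\Lambda$ has length at most $|\Lambda|/2$. So $\chi$ is not contained in $\sigma$, whence $\Delta'\ne\Delta$, and by \eqref{piece} the part of $\chi$ on $\sigma$ has length $<|\Lambda|/24$. Therefore the parts of $\chi$ on $\alpha$ and on $\beta$ both have length greater than $(\frac78-\frac1{24}-\frac12)|\Lambda|=|\Lambda|/3$. They start at $u$ and $u'$, because $w$ is not interior to $\chi$.
\end{proof}

For each $x\ne e$ choose a neighbour closer to $e$, called its parent. Let $\gamma_x$ be the geodesic from $x$ to $e$ obtained by taking parents. We say that $x$ is \emph{deep} in a cell $\Delta$ if the first $\lceil g(\Delta)/4\rceil$ edges of $\gamma_x$ exist and lie in $\Delta$. By \eqref{piece}, a vertex is deep in at most one cell.

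Let $x,y$ be neighbours, neither being the parent of the other. Let $u_0=u_0'$ be the one farther from $e$, and let $\alpha,\beta$ be the geodesics from $u_0$ to $e$ that end with $\gamma_x$ and $\gamma_y$ respectively. Apply Lemma \ref{exit} to the vertex $u_0$, and then to each cell that it produces, for as long as $\alpha$ and $\beta$ leave that cell at different vertices. We obtain a \emph{chain} of cells $\Delta_1,\dots,\Delta_r$. If $u_i,u_i'$ are the last vertices of $\alpha,\beta$ in $\Delta_i$, then
\begin{equation}\label{chain}
\alpha[u_{i-1},u_i]\text{ and }\beta[u_{i-1}',u_i']\text{ lie in $\Delta_i$ and have length}\ge g(\Delta_i)/3.
\end{equation}
Moreover $u_r=u_r'$, and from there on $\alpha$ and $\beta$ coincide.

Suppose that $v$ lies on $\alpha[u_{i-1},u_i)$, and that from $v$ the path $\alpha$ runs for at least $g(\Delta)/8$ steps in a cell $\Delta\ne\Delta_i$. Then
\begin{equation}\label{next}
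\dist(v,u_i)<g(\Delta_i)/24,\qquad\text{and }\Delta=\Delta_{i+1}\text{ if }i<r.
\end{equation}
Indeed, \eqref{piece} gives $\dist(v,u_i)<\min(g(\Delta),g(\Delta_i))/24$. So $\alpha$ stays in $\Delta$ for at least $g(\Delta)/12$ steps after $u_i$, and we apply \eqref{piece} to $\Delta$ and $\Delta_{i+1}$. The same holds for $\beta$.

\begin{lem}\label{sep}
For every $m$ there is $t$ such that vertices which are deep in two distinct cells of girth $\ge t$ are at distance $>m$.
\end{lem}

\begin{proof}
Fix a cell $\Delta$ of girth $g$. Say that $x$ has property $(a,\ell)$ if $\gamma_x$ has a segment of length $\ge\ell$ in $\Delta$ that starts at a vertex $v$ with $\dist(x,v)\le a$. We claim that if $g/8\le\ell\le g/4$, then every neighbour $y$ of such an $x$ has property $(a',\ell-a')$, where $a'=20(a+1)$.

This is clear if one of $x,y$ is the parent of the other. Otherwise we use the chain. The claim is again clear if $v$ does not precede $u_r$, so let $v\in\alpha[u_{i-1},u_i)$. Put $j=i-1$ if $\Delta=\Delta_i$, and $j=i$ otherwise. In the second case \eqref{chain} and \eqref{next} give $\dist(v,u_i)\le\dist(u_0,u_i)/8$. So in both cases $\dist(u_0,u_j)\le2(a+1)$. For $j\ge1$ we also have
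$$\dist(u_j,u_j')\le2g(\Delta_j)\le6\dist(u_0,u_j).$$
If $j<r$, then $\Delta=\Delta_{j+1}$, and $\beta$ runs in $\Delta$ from $u_j'$ for at least $g/3$ steps. If $j=r$, then $\beta$ follows $\alpha$ from $u_r$ on. This proves the claim.

Iterating, we find $a_m$, depending only on $m$, with the following property. If $x$ is deep in $\Delta$, $g\ge8a_m$ and $\dist(x,x')\le m$, then $x'$ has property $(a_m,g/4-a_m)$. If moreover $x'$ is deep in $\Delta'$, the two cells share a segment of $\gamma_{x'}$ of length at least $\min(g,g(\Delta'))/4-a_m$. For large girths \eqref{piece} forces $\Delta=\Delta'$.
\end{proof}

In each cell choose a vertex $b(\Delta)$ closest to $e$. For integers $0\le t\le|x|$ define $\Phi_t(x)\in\Gamma$ as follows. Look for the first vertex $v$ of $\gamma_x$ with $|v|\ge t$ that is deep in a cell $\Delta$ with $|b(\Delta)|\le t$. If there is one, put $\Phi_t(x)=b(\Delta)$. Otherwise $\Phi_t(x)$ is the vertex of $\gamma_x$ at distance $t$ from $e$. For $t<0$ put $\Phi_t(x)=e$.

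\begin{lem}\label{mark}
Let $x,y$ be neighbours. Then $\Phi_t(x)=\Phi_t(y)$ for all $t\le\min(|x|,|y|)$, except possibly for $t$ in one interval $[|v|-\diam\Delta,|v|]$, where $v$ is a vertex of $\gamma_x$ or $\gamma_y$ that is deep in $\Delta$.
\end{lem}

\begin{proof}
If $y$ is the parent of $x$, a difference can only be caused by the vertex $v=x$, and the assertion is clear. The same goes with $x,y$ exchanged.

Otherwise we use the chain. By \eqref{chain}, $x$ and $y$ are deep in $\Delta_1$, and $u_{i-1},u_{i-1}'$ are deep in $\Delta_i$ for $i\ge2$. By \eqref{next}, a deep vertex that precedes $u_{i-1}$ on $\gamma_x$, or $u_{i-1}'$ on $\gamma_y$, is deep in one of $\Delta_1,\dots,\Delta_i$.

Suppose that $|b(\Delta_i)|\le t$ for some $i$, and take the least such $i$. If $i\ge2$, then $|u_{i-1}|,|u_{i-1}'|\ge|b(\Delta_{i-1})|>t$. So for any value of $i$ we get $\Phi_t(x)=\Phi_t(y)=b(\Delta_i)$.

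If there is no such $i$, then $|u_r|>t$. Both values then equal $\Phi_t(u_r)$, unless a vertex $v$ preceding $u_r$ on $\gamma_x$ or $\gamma_y$ is deep in a cell $\Delta$ with $|b(\Delta)|\le t$. Among the deep vertices preceding $u_r$, choose $v$ with $|b(\Delta)|$ minimal. Then every exceptional $t$ satisfies $|b(\Delta)|\le t<|v|$.
\end{proof}

The next lemma splits a measure on a cell into a part that falls into bounded pieces and a part with square summable correlations.

\begin{lem}\label{split}
For each integer $r\ge1$ there are constants $L_r,M_r$ with the following property. For every cell $\Delta$ and every finite positive measure $\nu$ on its vertices, there are sets $U,R\subset\Delta$ such that:
\begin{itemize}
\item[(i)] $\nu(\Delta\setminus(U\cup R))\le2^{1-r}\nu(\Delta)$;
\item[(ii)] $U$ is a union of sets of diameter $\le L_r$ at mutual distances $>r$;
\item[(iii)] if $f\ge0$ on $\Gamma$ and $f^2\le\nu1_R$, then $\varphi(h)=\sum_xf(x)f(xh)$ satisfies $\|\varphi\|_{\ell_2(\Gamma)}\le M_r\nu(\Delta)$.
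\end{itemize}
\end{lem}

\begin{proof}
Put $g=g(\Delta)$ and $\eta=2^{-r}$. Balls are taken in $\Delta$, and $\nu_R=\nu1_R$. Start with $R=\Delta$. As long as there are $y\in\Delta$ and $k\ge0$ with $k+r\le g/4$ and
$$0<\nu_R(B(y,k+r))\le(1+\eta)\nu_R(B(y,k)),$$
call $R\cap B(y,k)$ a core, and remove $B(y,k+r)$ from $R$. This process stops. The cores are at mutual distances $>r$, and the removed points outside the cores have measure at most $\eta\nu(\Delta)$.

Each core lies in a ball $B(y,k)$ that is isometric to a tree. Discard from the core the points $x$ for which $\lfloor\dist(y,x)/r\rfloor$ lies in one residue class modulo $2^r$, choosing the class of least measure. What is left lies in annuli around $y$, of width at most $2^rr$ and at mutual distances $>r$. If such an annulus has inner radius $t$, split it according to the ancestor at distance $(t-r)_+$ from $y$. The resulting sets have diameter at most $L_r=2(2^r+1)r$, and they are at mutual distances $>r$. Their union $U$, over all cores, satisfies (i) and (ii).

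Since the process has stopped, for all $y\in\Delta$ and $k\le g/8$ we have
\begin{equation}\label{expand}
\nu_R(B(y,k))\le(1+\eta)^{-\lfloor k/r\rfloor}\nu_R(B(y,2k)).
\end{equation}
If $h\ne e$, $x\ne x'$ and $x,x',xh,x'h\in\Delta$, then by (F1) a geodesic word for $h$ can be read in $\Delta$ from both $x$ and $x'$. Lemma \ref{label}(b) then gives
\begin{equation}\label{far}
\dist(x,x')>48|h|.
\end{equation}
For $|h|>g/8$ this exceeds $\diam\Delta$, so $\varphi(h)$ has at most one non-zero term. Hence $\sum_{|h|>g/8}\varphi(h)^2\le\nu(\Delta)^2$. Also $\varphi(e)\le\nu(\Delta)$.

Now let $1\le k\le g/8$, and let $a\ge0$ be a unit vector of $\ell_2(\Gamma)$ supported on $\{|h|=k\}$. For $x\in\Delta$ put $w(x)=\sum_{h:\,xh\in\Delta}a(h)^2$. By \eqref{far}, the sum of $w$ over any ball of radius $2k$ is at most $1$. Using Cauchy--Schwarz twice and then \eqref{expand}, we get
\begin{align*}
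\Big(\sum_ha(h)\varphi(h)\Big)^2&\le\nu(\Delta)\sum_xw(x)\nu_R(B(x,k))\\
&\le(1+\eta)^{-\lfloor k/r\rfloor}\nu(\Delta)\sum_z\nu_R(z)\sum_{x\in B(z,2k)}w(x)\le(1+\eta)^{-\lfloor k/r\rfloor}\nu(\Delta)^2.
\end{align*}
This bounds $\sum_{|h|=k}\varphi(h)^2$, and summing over $k$ gives (iii).
\end{proof}

We realize the reduced $C^*$-algebra $A=C^*_r(\Gamma)$ by the right translations $(\rho(h)\xi)(x)=\xi(xh)$.

\begin{lem}\label{lr}
For every subfamily $\cl R\subset\cl F$, the algebra $A$ is locally reflexive.
\end{lem}

\begin{proof}
It suffices to check \eqref{LR} for unital $B$. Represent $B$ faithfully and with infinite multiplicity on a Hilbert space $\cl K$. Any state of $B\otimes_{\min}A$ is a limit of vector states along an ultrafilter on some set $I$. It is therefore a vector state for the action on the corresponding ultrapower $\cl H$ of $\ell_2(\Gamma;\cl K)$.

Extending the action of $A$ normally, we obtain a representation $\Pi$ of $B\otimes_{\max}A^{**}$ on $\cl H$. Let $J$ be the kernel of $B\otimes_{\max}A^{**}\to B\otimes_{\min}A^{**}$. The vectors annihilated by $\Pi(J)$ form a closed $\Pi$-invariant subspace $\cl H_0$. We must show that $\cl H_0=\cl H$.

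The algebra $\ell_\infty(I\times\Gamma)=C(\Omega)$ acts on $\cl H$ and commutes with $B$. The group $\Gamma$ acts on $\Omega$ on the right. Each Borel set $V\subset\Omega$ has a spectral projection $1_V$. We identify subsets of $I\times\Gamma$ with clopen subsets of $\Omega$, and points of $\Omega$ with ultrafilters.

\smallskip
\emph{First criterion.} Call an invariant Borel set $V$ amenable if there are Borel maps $\mu_m:V\to{\rm Prob}(\Gamma)$ with $\|s\mu_m(zs)-\mu_m(z)\|_1\to0$ for all $z\in V$ and $s\in S$. Then $1_V\cl H\subset\cl H_0$.

This is the usual averaging argument for amenable actions (cf.\ \cite{AD}). On $1_V\cl H$, the commutant $\cl N$ of $C(\Omega)$ is injective. The maps
$$T\mapsto\sum\nolimits_h\mu_m(\cdot)(h)\,\rho(h)T\rho(h)^*$$
are unital and completely positive on $\cl N$, and they fix $\cl N_0=\cl N\cap\rho(\Gamma)'$. By dominated convergence, any point-weak$^*$ cluster point has its range in $\cl N_0$. So $\cl N_0$ is injective, and the product map on $\cl N_0\otimes\cl N_0'$ is min-continuous \cite[Ch.~3 and 9]{BO}. Finally, $B$ acts through $\cl N_0$ and $A^{**}$ acts through $\cl N_0'$.

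\smallskip
\emph{Second criterion.} Suppose that the functional defined by $\zeta\in\cl H$ on $B\otimes_{\min}A$ is the limit, along the ultrafilter, of normal positive functionals $\omega_i$ of norm $\le1$ on $B(\ell_2(\Gamma;\cl K))$. Suppose also that $\sum_h|\omega_i(1\otimes\rho(h))|^2\le M^2$ for all $i$. Then $\zeta\in\cl H_0$.

Indeed, let $L=\rho(\Gamma)''$. By Kaplansky's density theorem, $|\omega_i(1\otimes a)|\le M\|a\|_2$ for all $a\in L$. So the limit $\tilde\omega$ of the $\omega_i$ on $B\otimes_{\min}L$ is normal on $1\otimes L$. By Cauchy--Schwarz, $a\mapsto\tilde\omega(b\otimes a)$ is normal for each $b\in B$. Hence the functional defined by $\zeta$ on $B\otimes A^{**}$ is the composition of $\tilde\omega$ with the map induced by $A^{**}\to L$. It therefore vanishes on $J$.

\smallskip
Let $W^t$ be the set of vertices that are deep in some cell of girth $\ge t$. Let $Z\subset\Omega$ be the intersection of the clopen sets $I\times W^t$.

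\smallskip
\emph{The set $\Omega\setminus Z\Gamma$ is amenable.} Let $z\notin Z\Gamma$. For each $j$ there is $t$ such that, for $z$-almost all $(i,x)$, the ball of radius $j$ around $x$ misses $W^t$. Hence $x^{-1}\Phi_{|x|-j}(x)$ is bounded along $z$, and it is $z$-almost everywhere equal to some $h_j(z)\in\Gamma$. The maps $h_j$ are Borel. Let $\mu_m(z)$ be the average of the point masses at $h_1(z),\dots,h_m(z)$.

Fix $s\in S$, and let $\epsilon=\pm1$ be the value of $|x|-|xs|$ along $z$. Apply Lemma \ref{mark} to $x$ and $xs$. If $|x|-|v|$ is bounded along $z$, then so is $\diam\Delta$, and only finitely many $j$ are exceptional. If it is unbounded, or if there is no exceptional interval, then no fixed $j\ge1$ is exceptional. Thus $s\,h_j(zs)=h_{j+\epsilon}(z)$ for all but finitely many $j$, and $\|s\mu_m(zs)-\mu_m(z)\|_1\to0$.

\smallskip
\emph{The space $1_Z\cl H$ lies in $\cl H_0$.} Let $\zeta\in1_Z\cl H$ be represented by unit vectors $(\zeta_i)$. Let $t_i$ be the largest integer $t\ge1$ with $\|1_{\Gamma\setminus W^t}\zeta_i\|\le1/t$, which exists because $\cap_tW^t=\emptyset$. Then $t_i\to\infty$ along the ultrafilter, so we may replace $\zeta_i$ by its restriction to $W^{t_i}$. Write $\zeta_i=\sum_\Delta\zeta_{i,\Delta}$, where $\zeta_{i,\Delta}$ is supported on the vertices deep in $\Delta$.

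For each $r$, apply Lemma \ref{split} to each measure $\nu=\|\zeta_{i,\Delta}(\cdot)\|^2$, and intersect the two sets obtained with the support of $\nu$. Taking unions over $\Delta$ and $i$ gives sets $U_r,R_r\subset I\times\Gamma$ with
$$\|1_{\Omega\setminus(U_r\cup R_r)}\zeta\|^2\le2^{1-r}.$$
By Lemma \ref{sep}, after removing from $U_r$ a negligible set of indices $i$, each of its fibres is a union of sets $Q$ of diameter $\le L_r$ at mutual distances $>r$. Choose a point $b(Q)$ in each of them.

If $x$ is within distance $r/2$ of such a set $Q$ in the fibre over $i$, let $\mu_r(i,x)$ be the point mass at $x^{-1}b(Q)$. Otherwise let it be the point mass at $e$. The map $\mu_r$ has finite range, so it extends to $\Omega$. Put $V=\liminf_rU_r$. For $z\in V\Gamma$ and $s\in S$ we have $s\mu_r(zs)=\mu_r(z)$ for all large $r$. By the first criterion, $1_V\zeta\in\cl H_0$.

Now let $T\subset R_r$ be clopen. Let $\omega_i$ be the sum over $\Delta$ of the vector functionals defined by $1_T\zeta_{i,\Delta}$. By Lemma \ref{sep}, for a fixed $b\otimes\rho(h)$ the cross terms between distinct cells vanish for almost all $i$. So the $\omega_i$ converge on $B\otimes_{\min}A$ to the functional defined by $1_T\zeta$. By Lemma \ref{split}(iii), the second criterion applies with $M=M_r$, and $1_T\zeta\in\cl H_0$. By regularity of the spectral measure, the same is true for all Borel sets $T\subset R_r$. By Borel--Cantelli, $\zeta$ is carried by $V\cup\bigcup_rR_r$. Hence $\zeta\in\cl H_0$.

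\smallskip
The subspaces $\rho(h)1_Z\cl H$ and $1_{\Omega\setminus Z\Gamma}\cl H$ together span a dense subspace of $\cl H$. So $\cl H_0=\cl H$.
\end{proof}

It remains to choose $\cl R$. We do this by a volume count of the kind used in \cite{P3}.

\begin{thm}\label{sharp}
For every $C>1$ there is a constant $c$ with the following property. For every integer $D\ge1$ there is a group $\Gamma$, generated by a finite set $S$ with $\log|S|\le cD$, such that $C^*_r(\Gamma)$ is locally reflexive and the span $E\subset C^*_r(\Gamma)$ of the generators satisfies
$$K_E(N,C)>N^D\qquad\text{for infinitely many }N.$$
\end{thm}

\begin{proof}
We keep the preceding notation. The bound on $|S|$ is given by Lemma \ref{label}, and local reflexivity by Lemma \ref{lr}.

For $\Theta\in\cl F_n$ and $s\in S$, let $\pi_\Theta(s)\in M_{N_n}$ be the matrix of the oriented edges of $\Theta$ labelled $s$. It is a contraction, since the labelling is reduced. Put
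$$x_\Theta=\sum\nolimits_{s\in S}\pi_\Theta(s)\otimes\rho(s)\in M_{N_n}(E).$$
Consider the bipartite graph on $\Theta\times\Gamma$ in which $(v,x)$ is joined to $(v',xs)$ whenever an edge labelled $s$ goes from $v$ to $v'$. This graph covers $\Theta$, and its adjacency operator has norm $\|x_\Theta\|$.

If $\Theta\in\cl R$, the components of this graph are copies of $\Theta$. If $\Theta\notin\cl R$, they are $d$-regular trees. Indeed, a cycle would give a non-trivial reduced path in $\Theta$ whose label is trivial in $\Gamma$. By (F2), part of this label would also be read along more than $g(\Delta)/2$ edges of some cell $\Delta$, contradicting Lemma \ref{label}(a). Thus, whatever the choice of $\cl R$,
\begin{equation}\label{two}
\|x_\Theta\|=d\ \text{ if }\Theta\in\cl R,\qquad\|x_\Theta\|=2\sqrt{d-1}\ \text{ if }\Theta\notin\cl R.
\end{equation}

Let $K=N_n^D$. Say that a tuple of contractions $(a_s)_{s\in S}$ in $M_K$ detects a subfamily $\cl R_n\subset\cl F_n$ if $\|\sum_s\pi_\Theta(s)\otimes a_s\|$ is at least $d/C$ for $\Theta\in\cl R_n$, and at most $2\sqrt{d-1}$ for all other $\Theta\in\cl F_n$. By \eqref{gap}, two tuples whose coordinates differ by at most $2/|S|$ in norm cannot detect different subfamilies. The unit ball of $M_K$ has a $1/|S|$-net with at most $(1+2|S|)^{2K^2}$ points. So at most $(1+2|S|)^{2K^2|S|}$ subfamilies are detected.

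For large $n$ this is less than the number $2^{N_n^{2D+1}}$ of all subfamilies of $\cl F_n$. For each such $n$ choose a subfamily $\cl R_n$ that is not detected, and let $\cl R$ be the union of these. If $K_E(N_n,C)\le N_n^D$, there is a map $u:E\to M_K$ satisfying \eqref{growth} with $N=N_n$. By \eqref{two}, the contractions $a_s=u(\rho(s))$ then detect $\cl R_n$, which is impossible.
\end{proof}

\begin{rem}
Theorems \ref{main} and \ref{sharp} show that, for each fixed $\vp\in(0,1]$, the best exponent valid for all $n$-dimensional subspaces of locally reflexive $C^*$-algebras is of order $\log n$. We have not determined its dependence on $\vp$. Our method also leaves open the question, raised in \cite{P2}, whether a $C^*$-algebra that is subexponential with some constant must be $1$-subexponential.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

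\bibitem{AD} C. Anantharaman-Delaroche, Action moyennable d'un groupe localement compact sur une alg\`ebre de von Neumann, \emph{Math. Scand.} 45 (1979), 289--304.

\bibitem{BH} B. Blackadar and D. Handelman, Dimension functions and traces on $C^*$-algebras, \emph{J. Funct. Anal.} 45 (1982), 297--340.

\bibitem{BR} B. Blackadar and M. R\o rdam, Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras, \emph{J. Algebra} 152 (1992), 240--247.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CGV} C.-F. Chen, J. Garza-Vargas and R. van Handel, A new approach to strong convergence II. The classical ensembles, arXiv:2412.00593.

\bibitem{DD} P. Dong and Z. Dong, Local reflexivity and exactness for reduced $C^*$-algebras of wreath products, arXiv:2610.34695.

\bibitem{EH} E. G. Effros and U. Haagerup, Lifting problems and local reflexivity for $C^*$-algebras, \emph{Duke Math. J.} 52 (1985), 103--128.

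\bibitem{GS} D. Gruber and A. Sisto, Infinitely presented graphical small cancellation groups are acylindrically hyperbolic, \emph{Ann. Inst. Fourier} 68 (2018), 2501--2552; arXiv:1408.4488.

\bibitem{H} U. Haagerup, Quasitraces on exact $C^*$-algebras are traces, \emph{C. R. Math. Acad. Sci. Soc. R. Can.} 36 (2014), 67--92.

\bibitem{HT1} U. Haagerup and S. Thorbj\o rnsen, Random matrices and $K$-theory for exact $C^*$-algebras, \emph{Doc. Math.} 4 (1999), 341--450.

\bibitem{HT2} U. Haagerup and S. Thorbj\o rnsen, A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group, \emph{Ann. of Math.} 162 (2005), 711--775.

\bibitem{JP} M. Junge and G. Pisier, Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$, \emph{Geom. Funct. Anal.} 5 (1995), 329--363.

\bibitem{K1} E. Kirchberg, On subalgebras of the CAR-algebra, \emph{J. Funct. Anal.} 129 (1995), 35--63.

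\bibitem{K2} E. Kirchberg, Exact $C^*$-algebras, tensor products, and the classification of purely infinite algebras, \emph{Proc. ICM (Z\"urich, 1994)}, Birkh\"auser, 1995, 943--954.

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988), 261--277.

\bibitem{O} D. Osajda, Small cancellation labellings of some infinite graphs and applications, \emph{Acta Math.} 225 (2020), 159--191.

\bibitem{P1} G. Pisier, Examples of non exact $1$-subexponential $C^*$-algebras, arXiv:1211.1548.

\bibitem{P2} G. Pisier, Random matrices and subexponential operator spaces, \emph{Israel J. Math.} 203 (2014), 223--273; arXiv:1212.2053.

\bibitem{P3} G. Pisier, Quantum expanders and geometry of operator spaces, \emph{J. Eur. Math. Soc.} 16 (2014), 1183--1219.

\bibitem{PS} G. Pisier and D. Shlyakhtenko, Grothendieck's theorem for operator spaces, \emph{Invent. Math.} 150 (2002), 185--217.

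\bibitem{Sa} H. Sako, Finite-dimensional approximation properties for uniform Roe algebras, arXiv:1212.5900.

\bibitem{ZD} Y. Zhao and Z. Dong, A locally reflexive and nonexact reduced group $C^*$-algebra, arXiv:2612.04945.

\end{thebibliography}

\end{document}
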